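\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{Minimal Area, Shortest Loops,\\ and Holomorphic Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a compact Riemann surface of genus at least two, consider the conformal
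metrics in which every non-contractible loop has length at least one. We show
that the least area is achieved by a continuous metric. This metric
degenerates at only finitely many points, and on an open dense set it is
real-analytic and has integrable geodesic flow. As a consequence, the optimal
systolic inequality in each such genus is attained by a continuous metric; it
is never attained by a smooth one. We also obtain a continuous solution of
Zwiebach's minimal-area problem on every punctured surface. The proofs encode
the shortest loops by a family of holomorphic disks, whose moduli satisfy a
first-order elliptic system.
\end{abstract}

\section{Introduction}

Systolic geometry began with Loewner's discovery that the area of a Riemannian
$2$-torus is at least $\sqrt3/2$ times the square of its {\em systole}, the
length of its shortest non-contractible loop, with equality for the flat
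hexagonal torus. Pu \cite{pu} and Bavard \cite{bav1} later found the optimal
metrics on the projective plane and on the Klein bottle. No optimal metric is
known on any surface of negative Euler characteristic. Gromov \cite{fill}
showed that the optimum is attained in a class of generalized length
structures, but the regularity of extremal metrics has, to the best of our
knowledge, remained an open problem. In particular, the local theory of
Calabi \cite{cal} and Bryant \cite{bry} takes regularity as a hypothesis.

The difficulty is already present in a single conformal class. By a {\em
conformal metric} on a Riemann surface $M$ we will mean an expression
$\rho|dz|$, where $\rho\geq0$ is a Borel function in each holomorphic chart.
Such a metric is {\em admissible} if
$$\int_\gamma\rho\,|dz|\geq1$$
for every non-contractible rectifiable loop $\gamma$. The problem is to
minimize the area $\int\rho^2$ among admissible metrics. Zwiebach \cite{zw}
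was led to the same problem by closed string field theory, where the
minimizers are meant to serve as string diagrams. Here too, their existence as
reasonably regular metrics has had to be assumed \cite{wz}.

The classical examples are those in which the shortest loops do not cross one
another. The minimizer is then the flat metric $|q|^{1/2}$ of a
Jenkins--Strebel quadratic differential \cite{str}, and its regularity comes
from the Cauchy--Riemann equation for $q$. In general, however, several
families of shortest loops cross, and the numerical work of Headrick and
Zwiebach \cite{hz1,hz2} displays curved metrics with singularities along
curves. Our main result applies no matter how the loops are arranged:

\begin{main}\label{A}
On any compact Riemann surface of genus $g\geq2$, there is an admissible
metric of least area which is continuous. It is of class $W^{1,2}$, it
vanishes at no more than $4(g-1)(2g+1)$ points, and it is positive and
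real-analytic on an open dense set $\Omega$. Every other admissible metric of
least area agrees with it almost everywhere.
\end{main}

Our substitute for $q$ comes from twistor theory. LeBrun and Mason \cite{lm}
study an ultra-hyperbolic equation by filling in a foliated circle bundle to a
disk bundle, on which the foliation becomes a complex structure. The fibers
then become holomorphic disks with boundary on a totally real submanifold, and
the original equation is traded for a first-order elliptic problem. We apply
this idea to the bundle of tangent lines of $M$. The shortest loops turn out
to define a holomorphic function on the disk bundle, which sends each fiber to
a holomorphic disk in $\CC$ with boundary on the unit circle. The topology of
$M$ bounds the degrees of these disks, and their moduli satisfy an elliptic
system. Their boundary values have a dynamical meaning:

\begin{main}\label{B}
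Over $\Omega$, the geodesic flow of the metric of Theorem \ref{A} has a first
integral which is non-constant on every unit tangent circle, and which is a
quotient of two homogeneous polynomials of degree at most $2g+1$ in the
velocity.
\end{main}

Now let the conformal class vary, and let $\sigma_g$ denote the infimum of
$\mbox{area}/\mbox{systole}^2$ over all smooth Riemannian metrics on the
closed orientable surface of genus $g$. Theorem \ref{A} supplies an extremal
metric, while the first integral shows that singularities are unavoidable:

\begin{main}\label{C}
For every $g\geq2$, the constant $\sigma_g$ is attained by a continuous
conformal metric with the properties listed in Theorems \ref{A} and \ref{B}.
It is not attained by any $C^\infty$ Riemannian metric. Indeed, no such metric
minimizes $\mbox{\rm area}/\mbox{\rm systole}^2$ even in its own conformal
class.
\end{main}

In string theory one also needs surfaces with punctures. Admissible metrics
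then have infinite area, and one minimizes the {\em reduced area}, whose
definition is recalled in \S\ref{punct}.

\begin{main}\label{D}
Let $M$ be a compact Riemann surface with a non-empty finite set removed, and
suppose that $\chi(M)<0$. Then $M$ has an admissible metric of least reduced
area, unique up to changes on a null set, which is continuous, vanishes at
only finitely many points, and is real-analytic on an open dense set. Near
each puncture it is a flat half-infinite cylinder of circumference $1$.
\end{main}

The closest earlier regularity theorem known to us is due to Katz and Sabourau
\cite{ks}, who showed that metrics which are extremal {\em among those of
non-positive curvature} are flat with finitely many cone points. We impose no
curvature condition. On the other hand, we do not determine the finer
structure of the nowhere dense set $M-\Omega$, and our degree bound requires
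orientability. As to method, the twistor space of a surface appears in
\cite{lmzoll}, and was developed for transport equations by Bohr and Paternain
\cite{bp}. For smooth metrics, Han \cite{han} has recently observed that an
invariant measure with uniform projection defines a bounded holomorphic
function on this space. The function used below is of that kind. What is new
here is its construction for a metric not yet known to be continuous, and its
use to prove regularity.

\section{Random Loops}\label{plans}

We begin with the dual of the minimal-area problem. This duality goes back to
Beurling; see \cite{bav2} for the systolic setting, and \cite{ads} for a
general theory. Until \S\ref{punct}, $M$ is a compact Riemann surface of genus
$g\geq2$.

Fix a smooth conformal background metric, with length element $ds$ and area
element $dA$, and use it to regard conformal metrics as functions. Let
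$\Gamma$ be the set of non-contractible Lipschitz loops $\RR/\ZZ\to M$, with
the uniform topology. Let $\lambda_\gamma$ be the arc-length measure which
$\gamma$ induces on $M$, counted with multiplicity.

\begin{defn}
A {\em plan} is a finite Borel measure $\Pi$ on $\Gamma$ such that
$\int\lambda_\gamma\,d\Pi=m\,dA$ for some $m\in L^2(M)$. We call $m$ the {\em
density} of the plan, and write $|\Pi|$ for its total mass.
\end{defn}

The conformal metric $m\,ds$ does not depend on the background.

Any loop can be smeared out into a plan. Given smooth vector fields
$Y_1,\dots,Y_l$, let $\phi_y$ be the time-one flow of $\sum y_iY_i$. Suppose
that the $Y_i$ span every tangent space, and let $y\in\RR^l$ be random, with a
smooth compactly supported density $\beta$. For small $\eps>0$, the maps
$y\mapsto\phi_{\eps y}(x)$ are submersions near the support of $\beta$, so the
random point $\phi_{\eps y}(x)$ has a density bounded independently of $x$.
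For each $\gamma\in\Gamma$, the law of $\phi_{\eps y}\circ\gamma$ is therefore
a plan of mass $1$.

\begin{prop}\label{dual}
There is a plan $\Pi\neq0$, with density $\rho$, such that
\begin{itemize}
\item[(i)] $|\Pi|=\int\rho^2dA=:\cA$;
\item[(ii)] $\int\rho\,m'\,dA\geq|\Pi'|$ for every plan $\Pi'$ with density
$m'$;
\item[(iii)] $\Pi$-almost every loop has $\rho$-length $1$; and
\item[(iv)] every admissible metric has area at least $\cA$, with equality
only if it agrees with $\rho$ almost everywhere.
\end{itemize}
\end{prop}

\begin{proof}
Choose plans $\Pi_j$ of mass $1$ whose densities $m_j$ have $L^2$ norms
tending to the infimum. We may assume that the loops have constant speed. The
mean Lipschitz constant is then $\int m_j\,dA$, which is bounded. The loops in
$\Gamma$ with Lipschitz constant at most $C$ form a compact set, so a
subsequence of the $\Pi_j$ converges weakly to a probability measure $\Pi_0$
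on $\Gamma$. We may also assume that $m_j$ converges weakly in $L^2$. For
continuous $\psi\geq0$, the function $\gamma\mapsto\int\psi\,d\lambda_\gamma$
is lower semi-continuous. Hence $\Pi_0$ is a plan, and its density $m$ is at
most the weak limit of the $m_j$. Thus $\Pi_0$ is a minimizer.

Plans of mass $1$ form a convex set, so $\int mm'\,dA\geq\|m\|^2$ for the
density $m'$ of any of them. Setting $\Pi=\Pi_0/\|m\|^2$ gives (i) and (ii).
Applying (ii) to restrictions of $\Pi$, we see that almost every loop has
$\rho$-length at least $1$, and (i) then gives (iii). Finally, an admissible
$\rho'$ satisfies $\int\rho'\rho\,dA\geq|\Pi|=\cA$, so (iv) follows from the
Cauchy--Schwarz inequality.
\end{proof}

Applying (ii) to a smeared loop, we find that
\begin{equation}\label{smear}
L_\eps(\gamma):=\int\Big(\int_{\phi_{\eps y}\circ\gamma}\rho\,ds\Big)
\beta(y)\,dy\ \geq\ 1\qquad\mbox{for every }\gamma\in\Gamma .
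\end{equation}
Thus, if $\rho$ has a continuous representative, this representative is
admissible, and so solves our problem. As a first step toward continuity, we
move the plan by diffeomorphisms, a device which Brenier \cite{bre} used for
generalized fluid flows.

\begin{prop}\label{sob}
The density $\rho$ belongs to $W^{1,2}(M)$. If $U\Subset U'$ are disks in a
holomorphic chart, and the background is $|dz|$ on $U'$, then
$\|\nabla\rho\|_{L^2(U)}\leq C(U,U')\|\rho\|_{L^2(U')}$. Moreover,
\begin{equation}\label{excess}
\int\big(L_\eps(\gamma)-1\big)\,d\Pi=O(\eps^2).
\end{equation}
\end{prop}

\begin{proof}
Lift each $\lambda_\gamma$ to the bundle of tangent lines of $M$, and
integrate with respect to $\Pi$. The result has the form
$\rho(x)\,dA(x)\,d\nu_x$, where $\nu_x$ is a probability measure on the lines
in $T_xM$. We represent a line by a unit vector $e$, defined up to sign.

Let the $Y_i$ be any vector fields, supported in a compact set $K$. If $J_y$
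is the Jacobian of $\phi_y$, the density $m_y$ of $(\phi_y)_*\Pi$ satisfies
$$m_y(\phi_y(x))=\frac{\rho(x)}{J_y(x)}\int|d\phi_y(e)|\,d\nu_x(e).$$
Hence $\|m_y\|^2$ is a smooth function of $y$, whose second derivatives near
$0$ are bounded by $C\int_K\rho^2$. It is minimal at $y=0$. Therefore
$$\|m_y-\rho\|^2+2\Big(\int\rho\,m_y\,dA-\cA\Big)=\|m_y\|^2-\cA
\leq C|y|^2\int_K\rho^2dA .$$
Both terms on the left are non-negative, by Proposition \ref{dual}(ii).
Averaging the bound on the second term gives (\ref{excess}). Since
$|m_y\circ\phi_y-\rho|\leq C|y|\,\rho\,1_K$, the bound on the first term gives
$\|\rho\circ\phi_y-\rho\|\leq C|y|\,\|\rho\|_{L^2(K)}$. Taking the $Y_i$ to be
coordinate translations, cut off inside $U'$, proves the gradient estimate.
\end{proof}

\section{Topological Constraints}\label{top}

We next show that the loops of $\Pi$ behave like the shortest closed geodesics
of a smooth metric. Fix coordinate disks $U\Subset U'$, with $U'$ relatively
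compact in a chart, and take the background to be $|dz|$ on $U'$. Choose the
spanning fields so that, on $U'$, the first two are the coordinate
translations and the others vanish. The functional $L_\eps$ makes sense for
arcs, and is additive. For an arc in $U$, it is the length with respect to a
standard mollification $\rho_\eps$ of $\rho$. Let $\mathfrak M\in L^2$ be the
maximal function of $(\rho+|\nabla\rho|)1_{U'}$, and let $\eps$ henceforth
tend to zero through powers of $2$.

\begin{defn}
A loop $\gamma\in\Gamma$ will be called {\em taut} if
\begin{itemize}
\item[(a)] $L_\eps(\gamma)=1+o(\eps^{3/2})$;
\item[(b)] $\lambda_\gamma$-almost every point of $U$ is a Lebesgue point of
$\rho$ and $\nabla\rho$ at which $\rho>0$; and
\item[(c)] $\int_U\mathfrak M\,d\lambda_\gamma<\infty$.
\end{itemize}
\end{defn}

Almost every loop of $\Pi$ is taut. Indeed, (\ref{smear}) and (\ref{excess})
show that $\sum_\eps\eps^{-3/2}(L_\eps-1)$ is $\Pi$-integrable, while (b) and
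(c) follow from $\int\lambda_\gamma\,d\Pi=\rho\,dA$. The next lemma is in the
spirit of the work of Figalli and Mandorino \cite{fm} on Sobolev potentials.

\begin{lem}\label{geod}
Let $\gamma$ be a taut loop, parameterized by arc length. On
$\gamma^{-1}(U)$, the momentum $p=\rho(\gamma)\gamma'$ agrees almost
everywhere with a locally absolutely continuous function, and
$p'=\nabla\rho(\gamma)$.
\end{lem}

\begin{proof}
Let $W$ be a smooth $\RR^2$-valued function with compact support in
$\gamma^{-1}(U)$, and set $\delta=\pm\eps^{3/2}$. By (\ref{smear}) and (a),
$$L_\eps(\gamma+\delta W)-L_\eps(\gamma)\geq-o(|\delta|).$$
Within distance $\eps$ of any $x\in U$ we have
$\rho_\eps+|\nabla\rho_\eps|+\eps|\nabla^2\rho_\eps|\leq C\,\mathfrak M(x)$.
By Taylor's theorem and (c), the left-hand side above therefore equals
$$\delta\int\big(\nabla\rho_\eps(\gamma)\cdot W+
\rho_\eps(\gamma)\,\gamma'\cdot W'\big)\,ds+O(\delta^2/\eps).$$
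Since $\delta$ may have either sign and $\delta/\eps\to0$, this integral tends
to zero. By (b), (c), and dominated convergence,
$\int(\nabla\rho(\gamma)\cdot W+p\cdot W')\,ds=0$.
\end{proof}

We say that a taut loop passes {\em regularly} through $x\in U$ if it does so
at a time when the continuous function $p$ is non-zero. Near such a time the
loop is $C^1$, with $\gamma'=p/|p|$. The usual cut-and-paste argument for
systoles can now be carried out.

\begin{lem}\label{odd}
If two taut loops pass regularly through $x\in U$ with distinct tangent lines,
then their intersection number is odd.
\end{lem}

\begin{proof}
A taut loop $\gamma$ visits $x$ at most once. For otherwise it splits at $x$
into two loops of positive length, one of which is non-contractible. By
(\ref{smear}), the other has $L_\eps\leq L_\eps(\gamma)-1\to0$. But it
contains an arc in $U$, whose $\rho_\eps$-length has a positive limit by (b)
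and (c).

Suppose that our two loops $\gamma_1,\gamma_2$ have even intersection number.
They cross transversally at $x$, so they must also meet at some $x'\neq x$.
Cut $\gamma_i$ into two arcs $a_i,b_i$ from $x$ to $x'$. These two arcs are
not homotopic with fixed endpoints. Thus each of $a_1,b_1$ is homotopic to at
most one of $a_2,b_2$, and vice versa. After interchanging $a_2$ and $b_2$ if
necessary, both $c=a_1a_2^{-1}$ and $c'=b_1b_2^{-1}$ are therefore
non-contractible. Now
$$L_\eps(c)+L_\eps(c')=L_\eps(\gamma_1)+L_\eps(\gamma_2)=2+o(\eps^{3/2}),$$
so (\ref{smear}) shows that $c$ satisfies (a). It inherits (b) and (c), and so
is taut. By Lemma \ref{geod}, its momentum is continuous at $x$. The momenta
of $\gamma_1$ and $\gamma_2$ at $x$ thus agree up to sign, which is a
contradiction.
\end{proof}

\begin{prop}\label{atoms}
For almost every $x$ with $\rho(x)>0$, the measure $\nu_x$ is supported on at
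most $2g+1$ lines.
\end{prop}

\begin{proof}
For almost every such $x\in U$, the measure $\nu_x$ is carried by the tangent
lines of taut loops passing regularly through $x$. Take $k$ such loops with
distinct tangent lines. Since $M$ is orientable, Lemma \ref{odd} shows that
their mod-$2$ intersection matrix has zeros on the diagonal and ones
elsewhere. This matrix differs from the identity by a matrix of rank one.
Hence $k-1\leq\dim H_1(M,\ZZ_2)=2g$.
\end{proof}

\section{Passing to the Twistor Space}\label{twistor}

We now isolate the local information obtained so far. In a holomorphic chart,
regard $e$ as a unit complex number, write $\partial=\partial/\partial z$, and
set
$$R=\rho^2,\qquad\mu_k=\int\bar e^{\,2k}\,d\nu_x(e),\qquad A_k=R^k\mu_k
\qquad(k\geq0).$$
Thus $A_0=1$ and $|A_k|\leq R^k$. The differential $A_k\,dz^{2k}$ is
independent of the chart. Where $\rho=0$, the choice of $\nu_x$ is immaterial.

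\begin{defn}
An {\em $N$-banded metric} on a Riemann surface is a conformal metric
$\rho|dz|$ of class $W^{1,2}_{loc}$, together with a measurable family of
probability measures $\nu_x$, each supported on at most $N$ tangent lines at
$x$, such that
\begin{equation}\label{chain}
\db A_{k+1}+\partial(RA_k)=(2k+1)A_k\,\partial R\qquad(k\geq0)
\end{equation}
holds, in the sense of distributions, in every holomorphic chart.
\end{defn}

All the terms make sense, because $\rho\in L^q_{loc}$ for every $q<\infty$.
For a smooth metric, (\ref{chain}) is the Guillemin--Kazhdan recurrence
\cite{gk} for the Fourier modes of an invariant measure.

\begin{prop}\label{banded}
The pair $(\rho,\nu)$ determined by $\Pi$ is a $(2g+1)$-banded metric.
\end{prop}

\begin{proof}
Let $\psi\in C_c^\infty(U)$. Along a taut loop, Lemma \ref{geod} gives
$\bar p\,'=2\partial\rho$, and so
$$\frac{d}{ds}\big(\psi\,\bar p^{\,2k+1}\big)=
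\bar p^{\,2k+1}(e\,\partial\psi+\bar e\,\db\psi)
+2(2k+1)\,\psi\,\bar p^{\,2k}\,\partial\rho ,$$
where $p=\rho e$. The left-hand side integrates to zero around the loop.
Integrating next with respect to $\Pi$, we obtain
$$\int_U\big(RA_k\,\partial\psi+A_{k+1}\,\db\psi
+(2k+1)\,\psi A_k\,\partial R\big)\,dA=0 .$$
This is (\ref{chain}), and Proposition \ref{atoms} bounds the number of lines.
\end{proof}

Consider any $N$-banded metric. Induction on $k$ and the Calder\'on--Zygmund
inequality show that $A_k\in W^{1,q}_{loc}$ for every $q<2$. Hence, almost
everywhere,
\begin{equation}\label{ptwise}
\db A_{k+1}+R\,\partial A_k=2kA_k\,\partial R .
\end{equation}
The {\em twistor space} of the metric is the disk bundle
$\cZ=\{(z,w):R|w|\leq1\}$ over the set $\{\rho>0\}$, equipped with the
distribution spanned by $\partial/\partial\bar w$ and
$$\mathfrak w=\db+Rw\,\partial-2(\partial R)\,w^2\frac{\partial}{\partial w}.$$
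Its boundary is identified with the bundle of tangent lines by setting
$w=\bar p^{\,-2}$, so that $Rw=e^2$. Where $\rho$ is smooth, the geodesic
equations $z'=p/\rho$, $\bar p\,'=2\partial\rho$ show that $\mathfrak w$
agrees along the boundary, modulo $\partial/\partial\bar w$, with a non-zero
multiple of the geodesic spray. This is the two-dimensional counterpart
\cite{lmzoll} of the involutive distribution of \cite{lm}.

Now set
\begin{equation}\label{FG}
F=1+2\sum_{k\geq1}A_kw^k=\int\frac{1+\bar e^{\,2}Rw}{1-\bar e^{\,2}Rw}\,d\nu(e),
\qquad G=\frac{F-1}{F+1}.
\end{equation}
Comparing powers of $w$, we see that (\ref{ptwise}) says precisely that
\begin{equation}\label{holo}
\mathfrak wF=0,\qquad\mbox{or equivalently}\qquad\mathfrak wG=0 .
\end{equation}
Thus $G$ is a holomorphic function on the twistor space. On each fiber it has
the form $G=B(Rw)$. If $\nu$ has exactly $d$ atoms, then $F$ is a rational
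function of degree $d$ which has positive real part in the disk and is
imaginary on its boundary. Hence $B$ is a Blaschke product of degree $d$, with
$B(0)=0$; conversely, each such product arises from exactly one $\nu$. Every
fiber of $\cZ$ has therefore become a holomorphic disk with boundary on the
unit circle, of degree at most $N$.

It will be convenient to place all of these disks in one Hilbert space. Set
$\tau=\rho/(1+\rho)$, and define the {\em state} of the metric at a point to
be
$$u=\Big(\frac{\tau\mu_k}{(k+1)^3}\Big)_{k\geq0}\in\cH:=\RR\oplus\ell^2(\CC).$$
Let $\cS\subset\cH$ be the compact set obtained by allowing all
$\tau\in[0,1]$ and all $\nu$ supported on at most $N$ lines. It has a single
point with $\tau=0$. Its open subset $\cS^\circ=\{0<\tau<1\}$ is the union of
strata $\cS_d$, $1\leq d\leq N$, on which $B$ has degree $d$. The degree is
lower semi-continuous on $\cS^\circ$.

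\begin{lem}\label{state}
The state of an $N$-banded metric belongs to $W^{1,2}_{loc}$, with local
bounds depending only on those for $\rho$. Any sequence of $N$-banded metrics
which is bounded in $W^{1,2}_{loc}$ has a subsequence along which $\rho$ and
all the $A_k$ converge, in every $L^q_{loc}$ with $q<\infty$, to those of an
$N$-banded metric.
\end{lem}

\begin{proof}
Where $\rho>0$, equation (\ref{ptwise}) reads
$$\db\mu_{k+1}+\partial\mu_k=
\big(k\mu_k\,\partial R-(k+1)\mu_{k+1}\db R\big)/R .$$
For $\eps>0$, the functions $b_k=(\tau-\eps)_+\,\mu_k$ lie in $W^{1,q}_{loc}$
for $q<2$, and so satisfy
$$|\db b_{k+1}+\partial b_k|\leq C(k+1)|\nabla\rho|,\qquad|b_k|\leq1,$$
with $C$ absolute. For compactly supported functions, $\partial$ and $\db$
give the same $L^2$ norm. Hence, for any cut-off function $\chi$,
$$\|\partial(\chi b_{k+1})\|\leq\|\partial(\chi b_k)\|+C\|\nabla\chi\|
+C(k+1)\|\chi\nabla\rho\| .$$
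By induction, $\|\nabla(\chi b_k)\|=O((k+1)^2)$, uniformly in $\eps$. Letting
$\eps\to0$ and summing over $k$ proves the first assertion.

Given a bounded sequence, Rellich's theorem now yields a subsequence along
which $\rho$ and $u$ converge almost everywhere. The limiting state lies in
$\cS$. Moreover, $\rho$ and the $A_k$ converge in every $L^q_{loc}$, and
$\nabla\rho$ converges weakly in $L^2_{loc}$. So (\ref{chain}) passes to the
limit.
\end{proof}

\section{Moduli of Disks}\label{moduli}

The only derivative of the metric in $\mathfrak w$ multiplies
$w^2\partial/\partial w$, which merely reparameterizes the disks. We can
therefore eliminate it by passing to invariants of reparameterization. At a
simple critical point, the invariant is the critical value. Critical values
are familiar as Riemann invariants in the theory of moment chains \cite{gt}
and of polynomial first integrals \cite{bm}. At multiple critical points we
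use a polynomial normal form, as in \cite{lev}.

Fix a state $u_*\in\cS_d$, with corresponding function $G_*=B_*(R_*w)$. A
Blaschke product of degree $d$ has $d-1$ critical points in the open unit
disk, counted with multiplicity, and none on the circle. Thus $wG_*'$ has $d$
zeros in $\{R_*|w|\leq1\}$, and they all lie in a disk $\{|w|<r_0\}$ with
$R_*r_0<1$. Let $\cE$ be the Banach space of bounded holomorphic functions on
the latter disk which vanish at $0$. Because $R_*r_0<1$, the power series in
(\ref{FG}) defines a smooth map $u\mapsto(R,G)\in\RR\times\cE$ on a whole
neighborhood of $u_*$ in $\cH$.

\begin{lem}\label{normal}
There is a holomorphic submersion $t$ from a neighborhood of $G_*$ in $\cE$ to
$\CC^d$, with $t(G_*)=0$, such that each $\ker dt_G$ contains $w^2G'$ and is
invariant under multiplication by $w$. At $G_*$, the kernel consists exactly
of the functions divisible by $w^2G_*'$.
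\end{lem}

Here $t$ will depend only on the restriction of $G$ to a compact subset of the
disk, so that $dt_G(w^2G')$ is defined even when $G'$ is unbounded.

\begin{proof}
Surround the distinct zeros $w_a$ of $wG_*'$ by small disks $\Delta_a$ with
disjoint closures. If $w_a\neq0$, write $G_*=c+\eta_*^n$, where $\eta_*$ is a
coordinate near $\overline{\Delta}_a$ which vanishes at $w_a$. Consider the
map
$$(P,\eta)\longmapsto P\circ\eta\in H^\infty(\Delta_a),\qquad
P(y)=y^n+t_{n-2}y^{n-2}+\cdots+t_0,\quad\eta\in H^\infty(\Delta_a).$$
Its derivative at $(y^n+c,\eta_*)$ is
$(\dot P,\dot\eta)\mapsto\dot P(\eta_*)+n\eta_*^{n-1}\dot\eta$, which is an
isomorphism. If $w_a=0$, write instead $G_*=c\,\eta_*^n$, with $n\geq1$,
$c\neq0$, and $\eta_*=w+O(w^2)$, and use
$$P(y)=t_1y+\cdots+t_ny^n,\qquad\eta\in w+w^2H^\infty(\Delta_a).$$
The derivative is then an isomorphism onto $wH^\infty(\Delta_a)$.

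By the inverse function theorem, each $G$ near $G_*$ can be written as
$P\circ\eta$ on each $\Delta_a$, with $(P,\eta)$ depending holomorphically on
$G$. Let $t(G)$ list the free coefficients of the polynomials, minus their
values at $G_*$. Each $w_a$ contributes as many coefficients as its
multiplicity as a zero of $wG_*'$, so there are $d$ in all.

A function lies in $\ker dt_G$ iff, on each $\Delta_a$, it has the form
$P'(\eta)\dot\eta$ with $\dot\eta$ bounded, and with $\dot\eta=O(w^2)$ when
$w_a=0$. This condition is preserved under multiplication by $w$. It holds for
$w^2G'=P'(\eta)\,w^2\eta'$; here $\eta'=G'/P'(\eta)$ is bounded because
$P'(\eta)$ is bounded away from zero near $\partial\Delta_a$. At $G_*$, the
condition amounts to divisibility by $w^2G_*'$, which has codimension $d$ in
$\cE$. So $t$ is a submersion near $G_*$.
\end{proof}

From now on we also regard $t$ as a smooth function near $u_*$ in $\cH$.

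\begin{prop}\label{ell}
After a linear change of coordinates in $\CC^d$, there are a constant
$\kappa<1$ and a matrix $Q(R,G)$, real-analytic near $(R_*,G_*)$ and of norm
at most $\kappa$, with the following property. The state $u$ of any $N$-banded
metric satisfies
\begin{equation}\label{belt}
\db(t\circ u)+Q\,\partial(t\circ u)=0
\end{equation}
at almost every point where $u$ lies in a fixed neighborhood of $u_*$.
\end{prop}

\begin{proof}
By Lemma \ref{normal}, multiplication by $Rw$ induces a matrix $Q$ on
$\cE/\ker dt_G=\CC^d$. Applying $dt_G$ to (\ref{holo}) kills the term
containing $\partial R$, and the chain rule gives (\ref{belt}). At $u_*$, the
quotient is annihilated by a power of $\prod(w-w_a)$. The eigenvalues of $Q$
are therefore among the numbers $R_*w_a$, and so have modulus less than $1$.
Hence $\|Q\|<1$ at $u_*$ for a suitable Hermitian norm, and the claim follows
by continuity.
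\end{proof}

Notice that (\ref{belt}) holds even at nearby states of degree greater than
$d$. On the stratum $\cS_d$ itself, $t$ is a complete set of invariants:

\begin{prop}\label{coord}
The stratum $\cS_d$ is a real-analytic manifold of dimension $2d$, on which
$t$ is a real-analytic coordinate system near $u_*$.
\end{prop}

\begin{proof}
We may parameterize $\cS_d$ by $R$, a unimodular factor, and the monic
polynomial of degree $d-1$ whose roots are the zeros of $B(\zeta)/\zeta$. By
Hurwitz's theorem, this gives the topology induced from $\cH$. A tangent
vector is determined by $(\dot R,\dot B)$, and we need only show that $dt$ is
injective at $u_*$.

Set $\zeta=Rw$ and $V=\dot B/B'$. Then
$$\dot G=\big(V+\zeta\dot R/R\big)\,B'(\zeta).$$
If $dt(\dot G)=0$, Lemma \ref{normal} says that $V+\zeta\dot R/R$ is
holomorphic on the closed unit disk, and is $O(\zeta^2)$. On the unit circle,
$\dot B/B$ is imaginary and $\zeta B'/B$ is real, so $V/\zeta$ is imaginary.
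By reflection, $V=a+ib\zeta-\bar a\zeta^2$, with $b$ real. The condition at
the origin now gives $a=0$ and $ib+\dot R/R=0$. Hence $\dot R=0$ and
$\dot B=0$.
\end{proof}

\section{Proving Regularity}\label{reg}

The ellipticity of (\ref{belt}) degenerates when the degree of a disk drops.
We will get around this by always working near a limiting state of the highest
available degree. The analytic tool is a Sobolev version of the monotonicity
lemma for pseudo-holomorphic curves \cite{gro}.

\begin{lem}\label{mono}
Let $D$ be a disk, let $f\in W^{1,2}(D,\CC^d)$, and let $v$ be a real function
with $\delta-v\in W^{1,2}_0(D)$, where $\delta>0$. Suppose that $v<\delta/2$
on a set of positive measure, and that
$$|\nabla v|\leq|\nabla f|,\qquad|\db f|\leq\kappa|\partial f|$$
almost everywhere on $\{v<\delta\}$, where $\kappa<1$. Then
$\int_D|\nabla f|^2\geq c\,\delta^2$, where $c>0$ depends only on $\kappa$.
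\end{lem}

\begin{proof}
Let $\omega$ be the standard K\"ahler form of $\CC^d$, and let $\psi\geq0$ be
continuous, with compact support in $(-\infty,\delta)$. We claim that
\begin{equation}\label{iso}
\int\psi(\lambda)\Big|\int_{\{v<\lambda\}}f^*\omega\Big|^{1/2}d\lambda
\leq\int_D\psi(v)\,|\nabla v|\,|\nabla f|
\end{equation}
whenever $f\in W^{1,2}$ and $\delta-v\in W_0^{1,2}$. Suppose first that $f$
and $v$ are smooth, with $\delta-v$ compactly supported. A primitive of
$\omega$ has integral at most $L^2$ around any closed curve of length $L$. For
each regular value $\lambda<\delta$, Stokes' theorem thus bounds
$|\int_{\{v<\lambda\}}f^*\omega|$ by $(\int_{\{v=\lambda\}}|\nabla f|)^2$, and
(\ref{iso}) follows from the co-area formula. In general, approximate $f$ and
$v$ in $W^{1,2}$ and almost everywhere. The right-hand sides converge, and so
do the inner integrals on the left whenever $\{v=\lambda\}$ has measure zero.
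This proves the claim.

Now let $E(\lambda)=\int_{\{v<\lambda\}}|\nabla f|^2$. On $\{v<\delta\}$ we
have $|\nabla f|^2dA\leq C^2f^*\omega$, with $C=C(\kappa)$. So (\ref{iso})
implies that $E^{1/2}\leq CE'$ almost everywhere below $\delta$. Moreover,
$E(\lambda)>0$ for $\delta/2<\lambda<\delta$, since otherwise
$\min(v,\lambda)$ would be the constant $\lambda$. The increasing function
$E^{1/2}$ therefore has derivative at least $1/(2C)$ almost everywhere on this
interval, and $E(\delta)\geq(\delta/4C)^2$.
\end{proof}

The {\em essential range} of a measurable map is the support of the image of
Lebesgue measure. For a $W^{1,2}$ map from a disk to $\cS$, it is compact and
contains the values of the boundary trace. It is also connected, since a
$\{0,1\}$-valued Sobolev function is constant.

\begin{prop}\label{small}
Let $u_j$ be the states of $N$-banded metrics defined near closed disks
$\overline D_j$. Suppose that $\int_{D_j}|\nabla u_j|^2\to0$, that the traces
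$u_j|_{\partial D_j}$ converge uniformly to a point $u_\infty$, and that the
essential ranges $\cK_j$ of $u_j|_{D_j}$ converge to $\cK$ in the Hausdorff
sense. If $\cK$ meets $\cS^\circ$, then $\cK$ is a single point.
\end{prop}

\begin{proof}
Suppose not. Being connected, $\cK$ then has no isolated points. Let $d$ be
the largest degree occurring in $\cK\cap\cS^\circ$. By lower semi-continuity,
$\cK\cap\cS_d$ is open in $\cK$, so it contains a point $u_*\neq u_\infty$.
Let $t$ be the function associated with $u_*$ in \S\ref{moduli}. Choose $r>0$
so small that the ball $\mathcal B=\{|u-u_*|\leq2r\}$ has the following
properties:
\begin{itemize}
\item $u_\infty\notin\mathcal B$, and $\cK\cap\mathcal B\subset\cS_d$;
\item $dt$ is bounded on $\mathcal B$, and Proposition \ref{ell} applies
there; and
\item $u_*$ is the only zero of $t$ in $\cS_d\cap\mathcal B$.
\end{itemize}
The last property can be arranged by Proposition \ref{coord}. Thus $t$ does
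not vanish on the part of $\cK$ in the shell $\{r\leq|u-u_*|\leq2r\}$. By
compactness, there is a $\delta>0$ such that, for all large $j$, we have
$|t|>\delta$ on the part of $\cK_j$ in this shell.

Define a Lipschitz function on $\cH$ by setting
$$\Theta(u)=\min\Big\{\delta,\ |t(u)|+\frac{\delta}{r}\big(|u-u_*|-r\big)_+\Big\}$$
on $\mathcal B$, and $\Theta=\delta$ elsewhere. Let $\chi$ be a smooth radial
cut-off which is supported in $\mathcal B$ and equals $1$ for $|u-u_*|\leq r$.
Set $v_j=\Theta\circ u_j$ and $f_j=(\chi t)\circ u_j$. For large $j$, the
trace of $v_j$ is $\delta$. Since $u_*\in\cK$, we also have $v_j<\delta/2$ on
a set of positive measure. Finally, our choice of $\delta$ ensures that
$|u_j-u_*|<r$ almost everywhere on $\{v_j<\delta\}$. On this set, therefore,
$v_j=|f_j|$ and $|\db f_j|\leq\kappa|\partial f_j|$. Lemma \ref{mono} now
gives
$$c\,\delta^2\leq\int_{D_j}|\nabla f_j|^2\leq C\int_{D_j}|\nabla u_j|^2
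\longrightarrow0,$$
which is a contradiction.
\end{proof}

We can now prove the central result of this article.

\begin{thm}\label{local}
Let $\rho|dz|$ be a non-zero $N$-banded metric on a connected Riemann surface.
After modification on a null set, the following hold.
\begin{itemize}
\item[(i)] The function $\rho$ and the state $u$ are continuous.
\item[(ii)] The zeros of $\rho$ are among those of a non-zero holomorphic
differential $A_m\,dz^{2m}$, with $1\leq m\leq N$.
\item[(iii)] On an open dense set $\Omega$, the function $\rho$ is positive,
the degree of $B$ is locally constant, and $\rho$ and $B$ are real-analytic.
\end{itemize}
\end{thm}

\begin{proof}
(i) Fix a point $x$, and let $\cK(x)$ be the intersection of the essential
ranges of $u$ on the disks $D_r$ centered at $x$. This set is non-empty,
compact, and connected. By Lemma \ref{state} and the Cauchy--Schwarz
inequality,
$$\int_0^{r_1}\big(\mathrm{osc}_{\partial D_r}u\big)^2\,\frac{dr}{r}
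\leq2\pi\int_{D_{r_1}}|\nabla u|^2<\infty .$$
So there are radii $r_j\to0$ along which the traces of $u$ converge uniformly
to a point. By Proposition \ref{small}, either $\cK(x)$ is a single point of
$\cS^\circ$, or it is the point $\tau=0$, or it lies in $\{\tau=1\}$.

Suppose that the last case occurs. Then $\rho$ is essentially unbounded on
every $D_r$, and $\rho\geq1$ almost everywhere near $x$. Thus $\log\rho$ and
$u/\tau$ are of class $W^{1,2}$ near $x$. Choose $r_j\to0$ so that the
oscillations of both on $\partial D_{r_j}$ tend to zero, and choose constants
$c_j>0$ so that the trace of $c_j\rho$ equals $1$ somewhere on this circle.
Equation (\ref{chain}) is invariant under scaling, so $(c_j\rho,\nu)$ is again
$N$-banded. Its state satisfies
$$|\nabla u_j|\leq C\big(|\nabla\log\rho|+|\nabla(u/\tau)|\big),$$
with $C$ independent of $j$. A subsequence therefore satisfies the hypotheses
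of Proposition \ref{small}. But the limit $\cK$ contains a point with
$\tau=1/2$ and a point with $\tau=1$, which is impossible.

Thus each $\cK(x)$ is a single point, with $\tau<1$. This point depends
continuously on $x$, and equals $u(x)$ almost everywhere.

(ii) Where $\rho>0$, the product $B$ vanishes at the origin to order at most
$N$. So there is a least $m\geq1$ with $A_m\not\equiv0$, and $m\leq N$. By
(\ref{ptwise}), $\db A_m=0$. Since $|A_m|\leq\rho^{2m}$, the claim follows.

(iii) The degree is bounded, integer-valued, and lower semi-continuous on the
open dense set $\{\rho>0\}$. It is therefore locally constant on an open dense
subset $\Omega$. Near a point of $\Omega$, Proposition \ref{coord} expresses
$(R,B)$ as a real-analytic function of $f=t\circ u$. Hence (\ref{belt})
becomes
$$\db f+Q(f)\,\partial f=0,$$
with $Q$ real-analytic. This system is elliptic, because $\|Q\|<1$, and $f$ is
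a continuous $W^{1,2}$ solution. The $L^q$ theory for continuous coefficients
gives $f\in W^{1,q}_{loc}$ for all $q<\infty$, and Schauder theory then gives
$f\in C^\infty$. Smooth solutions of real-analytic elliptic systems are
real-analytic \cite{mor}, so the proof is complete.
\end{proof}

Let us apply this to the metric of Proposition \ref{banded}. Its continuous
representative is admissible by (\ref{smear}), and is the unique minimizer by
Proposition \ref{dual}(iv). The differential $A_m\,dz^{2m}$ has $4m(g-1)$
zeros, with $m\leq2g+1$. This proves {\bf Theorem \ref{A}}.

Over $\Omega$, the function $G$ is real-analytic up to the boundary of $\cZ$,
and (\ref{holo}) says that its boundary value $B(e^2)$ is constant along
geodesics. Since $e^2=\dot z/\overline{\dot z}$, and the degree of $B$ lies
between $1$ and $2g+1$, this proves {\bf Theorem \ref{B}}.

\section{Isosystolic Consequences}\label{isosys}

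Let $\cA(M)$ denote the least area of an admissible metric on $M$. A
continuous metric can be approximated uniformly from above by smooth positive
ones. Hence $\cA(M)$ is the infimum of $\mbox{area}/\mbox{systole}^2$ over the
smooth Riemannian metrics in the conformal class, and $\sigma_g$ is the
infimum of $\cA$ over the moduli space of genus $g$. The following observation
is standard.

\begin{lem}\label{proper}
The function $\cA$ attains its infimum on the moduli space.
\end{lem}

\begin{proof}
If $\phi:M\to M'$ is a diffeomorphism of dilatation at most $K$, and $\rho'$
is admissible, then $(\rho'\circ\phi)\|d\phi\|$ is admissible, and has at most
$K$ times the area of $\rho'$. So $\cA$ is continuous. If $M$ contains a
non-contractible conformal cylinder of circumference $1$ and height $T$, then
$\cA(M)\geq T$, by the Cauchy--Schwarz inequality. Now the modulus of the
collar about a closed hyperbolic geodesic tends to infinity as its length
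tends to zero, while the hyperbolic surfaces of genus $g$ with systole at
least $\eps$ form a compact set \cite{mum}. Hence the sublevel sets of $\cA$
are compact.
\end{proof}

To exclude smoothness, we will use a result from dynamics \cite{ebe}.

\begin{thm}[Eberlein]\label{eber}
If a smooth Riemannian metric on a closed surface of genus at least $2$ has no
conjugate points, then its geodesic flow has a dense orbit in the unit tangent
bundle.
\end{thm}

\begin{prop}\label{never}
The metric of Theorem \ref{A} is never a $C^\infty$ Riemannian metric on all
of $M$.
\end{prop}

\begin{proof}
Suppose that $\rho$ is smooth and positive. Let $\Lambda$ be the set of unit
vectors tangent to non-contractible closed geodesics of length $1$. It is
compact and invariant under the geodesic flow. Since shortest loops have no
corners, the arguments of Lemma \ref{odd} and Proposition \ref{atoms} show
that $\Lambda$ meets each fiber in a finite set. Its complement $O$ is thus
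open, dense, and invariant.

By Proposition \ref{dual}(iii), $\nu_x$ is supported on lines of $\Lambda$ for
almost every $x$, and hence, by continuity, for every $x$. So $F$ extends
continuously to the part of $\partial\cZ$ corresponding to $O$. If $\theta$ is
the angular coordinate on the fibers, its boundary value is $if$, where
$$f(x,\theta)=\int\cot(\theta-\theta')\,d\nu_x(\theta'),\qquad
\frac{\partial f}{\partial\theta}=
-\int\frac{d\nu_x(\theta')}{\sin^2(\theta-\theta')}\leq-1 .$$
Because $F$ is holomorphic in $w$, equation (\ref{holo}) restricts to a
first-order equation with smooth coefficients on each circle bundle
$\{R|w|=r\}$. Letting $r\to1$, we find that the geodesic spray $X$ annihilates
$f$ in the sense of distributions. Being continuous, $f$ is therefore constant
along the orbits in $O$.

Now $f$ is smooth on the part of $O$ over $\Omega$, and hence on the open
dense set swept out by this part under the flow. Let
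$V=\partial/\partial\theta$ and $H=[V,X]$, so that $[X,H]=KV$, where $K$ is
the Gauss curvature. On this set, $Xf=0$ implies that $X^2(Vf)+K\,Vf=0$. Thus
a dense set of geodesics carry nowhere-vanishing normal Jacobi fields. By
Sturm's separation theorem, these geodesics have no conjugate points. Having
conjugate points is an open condition, so no geodesic has any.

Theorem \ref{eber} now provides a dense orbit, which must lie in $O$. Hence
$f$ is constant on $O$, contradicting the fact that $Vf\leq-1$.
\end{proof}

A smooth metric which minimizes $\mbox{area}/\mbox{systole}^2$ in its
conformal class would, after rescaling, be the metric of Theorem \ref{A}.
Thus {\bf Theorem \ref{C}} is a consequence of Lemma \ref{proper} and
Proposition \ref{never}.

\section{The Punctured Case}\label{punct}

Finally, let $M$ have $n\geq1$ punctures, with $\chi(M)<0$. Use local
coordinates to identify disjoint neighborhoods of the punctures with copies of
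$(\RR/\ZZ)\times[0,\infty)$, and take the background metric to be the product
metric there. Let $M_T$ be the compact surface obtained by cutting off these
ends at height $T$. The {\em reduced area} of an admissible metric is
$$\cA_{red}(\rho)=\lim_{T\to\infty}\Big(\int_{M_T}\rho^2dA-nT\Big).$$
The expression in parentheses is non-decreasing in $T$, since every horizontal
circle has $\rho$-length at least $1$.

For $T>1$, let $W_T$ be the double of $M_T$. This is a compact Riemann
surface, whose genus is at least $2$ and is independent of $T$. It consists of
two copies of $M_0$, which we call the {\em cores}, joined by $n$ {\em necks}
of height $2T$. Let $\rho_T$ be its metric of least area. By uniqueness,
$\rho_T$ is invariant under the reflection of $W_T$.

We will also need a comparison metric $\hat\rho$, equal to a large constant on
$M_1$ and to $1$ elsewhere. If the constant is large enough, then $\hat\rho$
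is admissible on $M$, its double is admissible on $W_T$, and every
non-contractible loop which meets a core has $\hat\rho$-length at least $2$.
Evidently $\cA_{red}(\hat\rho)<\infty$.

\begin{prop}\label{limit}
Along some sequence $T\to\infty$, the metrics $\rho_T$ converge on $M$, in the
sense of Lemma \ref{state}, to a continuous admissible banded metric $\rho$.
Up to changes on a null set, $\rho$ is the unique minimizer of $\cA_{red}$.
\end{prop}

\begin{proof}
Let $\rho'$ be admissible on $M$. Replace it by $\max(\rho',1/T)$ on the ends,
restrict it to $M_T$, and double it. The result is admissible on $W_T$.
Indeed, a loop which meets both cores crosses a neck, and so has length at
least $2$. Any other non-contractible loop can be folded, without changing its
length, onto a homotopic loop in one copy of $M_T$. For $S\leq T$, we
therefore have
\begin{equation}\label{red}
\int_{M_S}\rho_T^2\,dA-nS\ \leq\ \int_{M_T}\rho_T^2\,dA-nT\ \leq\
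\cA_{red}(\rho')+\frac nT .
\end{equation}
Taking $\rho'=\hat\rho$ shows that the $\rho_T$ are bounded in $L^2_{loc}$,
and hence in $W^{1,2}_{loc}$ by Proposition \ref{sob}. Lemma \ref{state} and
Theorem \ref{local} now yield a continuous banded limit $\rho$. For any fixed
loop in $M$, smeared by compactly supported fields which span the tangent
spaces near it, inequality (\ref{smear}) passes to the limit. Hence $\rho$ is
admissible. Letting first $T$ and then $S$ tend to infinity in (\ref{red})
gives $\cA_{red}(\rho)\leq\cA_{red}(\rho')$. Uniqueness follows from the
identity
$$\cA_{red}\Big(\frac{\rho+\rho'}{2}\Big)+\frac14\int_M(\rho-\rho')^2dA
=\frac{\cA_{red}(\rho)+\cA_{red}(\rho')}{2},$$
since the average of two admissible metrics is admissible.
\end{proof}

\begin{prop}\label{ends}
Near each puncture, $\rho$ is a flat half-infinite cylinder of circumference
$1$.
\end{prop}

\begin{proof}
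Let $\Pi_T$ be the plan on $W_T$ given by Proposition \ref{dual}. Let $\Pi_T'$
be its restriction to the loops which meet a core, and let $m_T'$ be the
density of $\Pi_T'$. Integrating $\hat\rho$-length against $\Pi_T$ gives
$$\cA(W_T)+|\Pi_T'|\leq\int_{W_T}\rho_T\hat\rho\,dA\leq
\frac12\Big(\cA(W_T)+\int_{W_T}\hat\rho^{\,2}dA\Big).$$
Since $\cA(W_T)\geq2nT$, the masses $|\Pi_T'|$ are bounded.

The other loops of $\Pi_T$ lie in the necks, so any two of them have
intersection number zero. By Lemma \ref{odd}, they contribute at most one line
to almost every $\nu_x$. The holomorphic quadratic differential
$q_T=A_1dz^2$ of $\rho_T$ therefore satisfies
\begin{equation}\label{defect}
0\leq\rho_T^2-|q_T|\leq2\rho_Tm_T' .
\end{equation}
The right-hand side has integral $2|\Pi_T'|$. Thus the locally uniform limit
$q$ of the $q_T$ satisfies $\int_M(\rho^2-|q|)\,dA<\infty$.

On each end, the integral of $\rho^2$ between heights $j$ and $j+1$ tends to
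$1$, and hence so does that of $|q|$. In the cylindrical coordinate, $q$ is
therefore bounded, and converges to a constant of modulus $1$. Choose $S$ so
that $|q|>1/2$ above height $S$ on every end. For large $T$ in our sequence,
$\rho_T\geq|q_T|^{1/2}\geq1/2$ between heights $S$ and $S+3$. No loop of
$\rho_T$-length $1$ can cross one of these bands, or one of their mirror
images. So $m_T'=0$ between heights $S+3$ and $T$, and (\ref{defect}) shows
that $\rho^2=|q|$ above height $S+3$. The coordinate $\int\sqrt q$ now
identifies a neighborhood of each puncture with a flat half-infinite cylinder,
whose period has modulus $1$.
\end{proof}

By Theorem \ref{local}, $\rho$ is real-analytic on an open dense set, and its
zeros are discrete. By Proposition \ref{ends}, they lie in a compact set, and
so are finite in number. Together with Proposition \ref{limit}, this proves
{\bf Theorem \ref{D}}.

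\end{document}
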